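\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{conjecture}[subsubsection]{Conjecture}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Z}{\mathbb Z}
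\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Zbar}{\overline{\mathbb Z}}
\newcommand{\Ybar}{\overline Y}
\newcommand{\OO}{\mathscr O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\fn}{\mathfrak n}
\newcommand{\git}{/\!\!/}

\title{Potential density of integral points in Betti moduli spaces of rank three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be a smooth quasi-projective complex variety of any dimension. We prove that integral points are potentially dense in the relative character varieties of $Y$ for $\GL_3$, $\SL_3$ and $\PGL_3$, with arbitrary integral boundary data. More generally, a conjecture of Coccia and Litt holds for every Chevalley group whose simple factors have type $A_1$ or $A_2$. The proof uses harmonic maps to buildings to construct algebraic bending deformations of local systems. In rank three, either these deformations spread one integral point over a whole component, or the component comes from a curve.
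\end{abstract}

\maketitle

\section{Introduction}

\subsection{Conjecture and main result}
Let $Y$ be a smooth connected quasi-projective complex variety. Choose a smooth projective $\Ybar\supset Y$ whose boundary $D=D_1\cup\dots\cup D_n$ has simple normal crossings, and let $\gamma_i$ be a meridian of $D_i$. For a Chevalley group $G$, that is, a split reductive group scheme over $\Z$, the \emph{character variety} is
$$X_G(Y)=\Hom(\pi_1(Y),G)\git G.$$
Evaluation on the $\gamma_i$ maps it to $(G\git G)^n$, where $G$ acts on itself by conjugation. The fibre over $\underline C$ is the \emph{relative character variety} $X_{G,\underline C}(Y)$.

\begin{conjecture}[{Coccia--Litt \cite[Conjecture 1.1.1]{CL}}]\label{conj}
Let $K$ be a number field and $\underline C\in(G\git G)(\OO_K)^n$. For some finite extension $L/K$, the $\OO_L$-points of $X_{G,\underline C}(Y)$ are Zariski-dense in its generic fibre.
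\end{conjecture}

Coccia and Litt prove this for $\SL_2$ and $\PGL_2$ \cite[Theorem 1.1.2]{CL}. We prove it in rank three.

\begin{theorem}\label{thm:main}
Let $G$ be a Chevalley group whose simple factors all have type $A_1$ or $A_2$, for example $\GL_3$, $\SL_3$ or $\PGL_3$. Let $K$ be a number field and $\underline C\in(G\git G)(\OO_K)^n$. There is a finite extension $L/K$ such that the representations $\pi_1(Y)\to G(\OO_L)$ with boundary data $\underline C$ have Zariski-dense image in the generic fibre of $X_{G,\underline C}(Y)$.
\end{theorem}

There is no restriction on $\dim Y$, the boundary data need not be quasi-unipotent, and one field $L$ serves for all components.

The proof in rank two rests on the classification results of \cite{CS,LPT}, which reduce the positive-dimensional components to the case of curves. We use no such classification. Instead we start with an unbounded local system over a non-archimedean field. Its harmonic map to the building determines a multivalued holomorphic $1$-form $\lambda$. Given a form with rational periods close to $\Re(\zeta\lambda)$, where $\zeta\notin\R$, we bend the local system along the level sets of this form (Theorem \ref{thm:gluing}). The result is an algebraic family of local systems over $\Gm$.

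These families are used twice. Over $p$-adic fields they make a local system as close to bounded as we wish, and this gives density of $\Zbar$-points (Proposition \ref{prop:Zbar}). To stay inside one number field, we need the Galois conjugates of a bending to commute, so that they combine into a family parametrized by a torus over the ground field. In rank three this happens unless the local system comes from a curve (Proposition \ref{prop:dichotomy}). A duality argument shows that these tori move a general point in every direction (Proposition \ref{prop:criterion}). Curves are treated separately in \S\ref{sec:curves}.

We do not prove Conjecture \ref{conj} for any other simple type. Remark \ref{rem:rank4} explains where the argument stops.

\subsection{Motivation and related work}
The question whether one number field suffices is raised in \cite[Question 5.4.3(2)]{Litt}. Beyond \cite{CL}, the closest result is \cite[Theorem 1.1]{OAI}, which proves potential density for $\SL_r$ in every rank when $Y$ is a \emph{curve} and the boundary monodromy is quasi-unipotent. That paper leaves aside higher-dimensional $Y$ in rank greater than two. It overlaps with the quasi-unipotent case of our \S\ref{sec:curves}, and we do not use it.

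For isolated points, Conjecture \ref{conj} contains Simpson's integrality conjecture \cite{Sim}. Integrality was proved for cohomologically rigid local systems in \cite{EG,KP}, and for privileged local systems in \cite{EG2}; see \cite{MW} for the latter in rank three. Theorem \ref{thm:main} applies to isolated points whether or not they are reduced. In particular it removes the integrality hypothesis from the theorem of Langer and Simpson \cite{LS} on rigid $\SL_3$-local systems. De Jong and Esnault \cite{dJE} construct $\overline{\Z}_\ell$-points of Betti moduli spaces by means of companions. The use of Rumely's theorem to pass from local to global integral points in this setting appears in their work and in \cite{LL}.

Several of our tools have earlier sources. The forms attached to a harmonic map go back to Gromov--Schoen \cite{GS} and were developed by Katzarkov, Zuo and Eyssidieux; see \cite{Eys,BDDM}. Bending along a simple closed curve, and its Hamiltonian, are as in Goldman \cite{Gol}. Splitting a local system away from walls and twisting the summands is the idea behind the spectral networks of Gaiotto--Moore--Neitzke \cite{GMN}, which were related to buildings in \cite{KNPS}. The cell decompositions in \S\ref{sec:curves} follow Deodhar \cite{Deo} and Mellit \cite{Mel}. The reductions in \S\ref{ss:nondense} and \S\ref{ss:isogeny} adapt those of \cite[\S7]{CL}.

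\section{Notation}\label{sec:notation}

In \S\S\ref{sec:dynamics}--\ref{sec:curves} we assume $r\in\{2,3\}$ and $1\le\dim Y\le2$. We use the following conventions.
\begin{itemize}
\item A \emph{boundary condition} is a tuple $\cC=(\cC_i)$, where $\cC_i\subset\PGL_{r,\Qbar}$ is the closure of a conjugacy class whose eigenvalue ratios are algebraic units. For example, $\cC_i$ may be a \emph{Steinberg fibre}, meaning the fibre of $\PGL_r\to\PGL_r\git\PGL_r$ over a $\Zbar$-point.
\item $\Hom_\cC(Y)$ is the reduced variety of representations $\rho\colon\pi_1(Y)\to\PGL_r$ with $\rho(\gamma_i)\in\cC_i$. We enlarge $K$ so that its geometric components are defined over $K$.
\item $R$ is a \emph{dense component} of $\Hom_\cC(Y)$, meaning an irreducible component whose generic point is a representation with Zariski-dense image. We write $\Omega\supset\Qbar$ for an algebraic closure of $K(R)$.
\item $R(\OO_L)$ and $R(\Zbar)$ are the sets of points of $R$ with values in $\PGL_r(\OO_L)$ and $\PGL_r(\Zbar)$. The \emph{coordinates} of a representation are the entries of the matrices by which fixed generators of $\pi_1(Y)$ act on $M_r$. They detect integrality.
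\item For a representation $\rho$, we write $\cA$ for the associated local system of matrix algebras and $\ad\rho$ for its traceless part. Locally $\cA=\End(V)$ with $V$ of rank $r$.
\end{itemize}

\section{Dynamics on representation varieties}\label{sec:dynamics}

In this section we define the deformations that we will use, and give a criterion for them to produce a dense set of integral points.

\subsection{Bending}
Let $k$ be an extension of $K(R)$, and let $\rho\in R(k)$ be the generic point.

\begin{definition}\label{def:bending}
A \emph{bending} $E$ of $\rho$ consists of a dense Zariski-open $Y^\circ\subset Y$, a finite cover of $Y^\circ$ by analytically open sets $U_p$, and flat sections $E_{pq}$ of $\cA$ on $U_p\cap U_q$, such that:
\begin{enumerate}[(a)]
\item at each point, the $E_{pq}$ defined there commute, are diagonalizable with integer eigenvalues, and satisfy $E_{pq}+E_{qs}=E_{ps}$;
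\item for every smooth algebraic curve mapping to $Y^\circ$, each puncture has a punctured neighbourhood mapping into a single $U_p$.
\end{enumerate}
A bending over $\Omega$ is \emph{abelian} if at each point all the conjugates $\sigma(E_{pq})$, for $\sigma\in\Gal(\Omega/K(R))$, commute with one another.
\end{definition}

Reglue the local systems $\cA|_{U_p}$ using conjugation by $z^{E_{pq}}$. This gives a representation $\rho_z$ of $\pi_1(Y^\circ)$ in $\PGL_r(k[z^{\pm1}])$ with $\rho_1=\rho$. By (b), the monodromy around each divisor of $\Ybar\setminus Y^\circ$ is unchanged up to conjugacy. So $\rho_z$ factors through $\pi_1(Y)$ and lies in $\Hom_\cC(Y)$. It lies in $R$, since $\rho$ is on no other component. Its derivative at $z=1$ defines a class $[E]\in H^1(Y,\ad\rho)$.

\subsection{Hamiltonians}\label{ss:ham}
Now take $k=\Omega$. If $\dim Y=2$, fix a very ample linear system on $\Ybar$. A \emph{test curve} is the intersection with $Y$ of a smooth member transverse to $D$. If $\dim Y=1$, the only test curve is $Y$.

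Call a class in $H^1(Y,\ad\rho)$ \emph{parabolic} if it vanishes on each $\gamma_i$. Cup product and trace on a test curve give a pairing $\omega$ on parabolic classes. It does not depend on the curve, because any two test curves are isotopic in $Y$. The classes $[E]$ are parabolic. So is the class $\xi_\partial$ obtained by applying a derivation $\partial$ of $\Omega/\Qbar$ to $\rho$, because $\rho(\gamma_i)$ is conjugate to a matrix over $\Qbar$.

Let $E$ be a bending and $S$ a test curve meeting $Y^\circ$. Shrink $Y^\circ$ so that $S^\circ=S\cap Y^\circ$ is affine. Lift $\rho|_{S^\circ}$ to $\SL_r$, obtaining a local system $V$. Triangulate the completion of $S^\circ$ with the punctures inside faces, so that each closed face $\tau$, less its punctures, lies in some $U_{p(\tau)}$. For an oriented edge $e$ with $\tau$ on its left and $\tau'$ on its right, put $E_e=E_{p(\tau)p(\tau')}$.

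At each vertex choose a basis of $V$ diagonalizing the $E_{pq}$. Let $T_e$ be the matrix of parallel transport along $e$, and $d_{e,m}$ its determinant on the $m$-eigenspace of $E_e$. We call
$$H=\prod_e\prod_{m\in\Z}d_{e,m}^{\,m}\in\Omega^\times$$
a \emph{Hamiltonian} of $E$.

\begin{lemma}\label{lem:ham}
Up to sign, $H$ is independent of the bases. For every derivation $\partial$ of $\Omega/\Qbar$ we have $\partial H/H=\pm\omega([E],\xi_\partial)$.
\end{lemma}
\begin{proof}
By (a), the signed sum of the $E_e$ at each vertex is zero. This gives the first claim. It also shows that $\sum_e e\otimes E_e$ is a cycle on $S^\circ$ with coefficients in $\End V$. This cycle is Poincar\'e dual to a compactly supported lift of the \v Cech class of $(E_{pq})$. Now
$$\partial H/H=\sum_e\tr(E_e\,T_e^{-1}\partial T_e)$$
is the value on this cycle of the cocycle $e\mapsto T_e^{-1}\partial T_e$, which represents $\xi_\partial$.
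\end{proof}

\subsection{A criterion for potential density}

\begin{lemma}\label{lem:units}
Let $L\supset K$ be a totally complex number field of degree at least $4$, and $L'$ a finite \'etale $L$-algebra. Put $X=\Res_{L'/L}\Gm\times\mathbb A^b$, and let $f\colon X\to R$ be an $L$-morphism. If $f(x)\in R(\OO_L)$ for some $x\in X(L)$, then $f(X)$ lies in the closure of $R(\OO_L)$.
\end{lemma}
\begin{proof}
Translate $x$ by $(u,v)\in\OO_{L'}^\times\times\OO_L^b$ with $u\equiv1$ and $v\equiv0$ modulo an integer that clears all denominators. The image under $f$ remains integral. It therefore suffices to show that $\OO_{L'}^\times$ is Zariski-dense in the torus $\Res_{L'/L}\Gm$. We may assume that $L'$ is a field.

The embeddings $\sigma\colon L'\to\mathbb C$ extending a fixed embedding of $L$ define distinct infinite places of $L'$, and they do not define all of them. By Dirichlet's theorem the functions $\log|\sigma(u)|$ on $\OO_{L'}^\times$ are linearly independent. So no nontrivial character of the torus kills $\OO_{L'}^\times$.
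\end{proof}

\begin{proposition}\label{prop:criterion}
Suppose that $R(\Zbar)$ is dense in $R$. Then one of the following holds.
\begin{enumerate}
\item $R(\OO_L)$ is dense in $R$ for some number field $L$.
\item There are a field $k\supset\Qbar$ and a $\Qbar$-embedding $\Omega\subset\bigcup_m k((t^{1/m}))$ such that $|h|>1$ for some conjugation-invariant regular function $h$ on $R$, while $|H|=1$ for every Hamiltonian $H$ of every abelian bending.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $d=\dim R-\dim\PGL_r$. The general orbit in $R$ is closed and has trivial stabilizer. So the ring of invariant functions has transcendence degree $d$, and the classes $\xi_\partial$ form a space of dimension $d$. This space contains all the classes $[E]$.

Suppose first that the classes of abelian bendings do not span it. By Lemma \ref{lem:ham}, their Hamiltonians generate a field $k_0$ of transcendence degree less than $d$ over $\Qbar$. Choose an invariant function $h$ transcendental over $k_0$, and complete it to a transcendence basis $h,h_2,\dots$ of $\Omega/k_0$. Let $k$ be the algebraic closure of $k_0(h_2,\dots)$. Sending $h$ to $t^{-1}$ gives an embedding as in (2).

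Now suppose that finitely many abelian bendings span. Let $E$ be one of them. Only finitely many values of the $E_{pq}$ enter into the generators and relations of $\rho_z$, and they are defined over a finite extension $K'$ of $K(R)$. Reglue by $\prod_\sigma z_\sigma^{\sigma(E_{pq})}$, where $\sigma$ runs over the $K(R)$-embeddings $K'\to\Omega$. This is a cocycle because $E$ is abelian, and the construction is Galois-equivariant. It defines a $K(R)$-morphism
$$\Res_{K'/K(R)}\Gm\longrightarrow R_{K(R)},\qquad 1\mapsto\rho,$$
whose differential at $1$ has $[E]$ in its image.

Spread these morphisms out. We obtain a smooth dense open $R'\subset R$, tori $\mathbb T_j$ over $R'$, and morphisms $f_j\colon\mathbb T_j\to R$ that restrict to the inclusion on the identity section. After shrinking $R'$, the fibres of the $\mathbb T_j$ together with conjugation span the tangent space at every point of $R'$.

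Choose $L$ as in Lemma \ref{lem:units} with $R'\cap R(\OO_L)\neq\emptyset$. Let $Z$ be a component of maximal dimension of the closure of this set in $R'$. By Lemma \ref{lem:units}, the irreducible set $f_j(\mathbb T_j|_Z)$ lies in the closure of $R(\OO_L)$. It contains $Z$, so it lies in the closure of $Z$. Similarly the closure of $Z$ is stable under conjugation, as $\PGL_r(\OO_L)$ is Zariski-dense in $\PGL_r$. Thus $Z$ has full tangent space at its smooth points, and (1) holds.
\end{proof}

\section{Harmonic maps to buildings}\label{sec:harmonic}

Let $F\supset K(R)$ be a complete discretely valued field, and $\rho\in R(F)$ the generic point. We assume that algebraic units have absolute value $1$, so that each $\rho(\gamma_i)$ generates a bounded group. The building of $\PGL_r(F)$ is the space of norms on $F^r$ up to scaling. An apartment consists of the norms for which a given basis is orthogonal.

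\subsection{Spectral forms}
We use the following theorem of Breiner, Dees and Mese. It extends \cite{GS} to buildings that need not be locally finite.

\begin{theorem}[{\cite[Theorems 1.1 and 1.3]{BDM}}]\label{thm:BDM}
Let $M$ be a complete K\"ahler manifold of finite volume. Let $\pi_1(M)$ act isometrically on a Euclidean building, with no fixed point at infinity. If there is an equivariant map of finite energy from $\widetilde M$ to the building, then there is an equivariant harmonic map $u$ of finite energy. Outside a closed set of Hausdorff codimension at least $2$, it is locally a pluriharmonic map into an apartment.
\end{theorem}

The map $u$ is locally Lipschitz \cite{KS}. We call the complement of the exceptional set the \emph{regular set}.

We apply the theorem to $Y$ with a metric of Poincar\'e type. There is no fixed point at infinity, since $\rho$ is Zariski-dense. Near each point of $\Ybar$ the local fundamental group of $Y$ is generated by commuting bounded elements, so it fixes a point of the building. Take barycentres of such points, weighted by a partition of unity on $\Ybar$. This gives an equivariant Lipschitz map, and it has finite energy.

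We regard $u$ as a continuous family of norms $|\cdot|_y$ on $V$, scaled so that the norm on $\det V$ is locally constant. The operator norms on $\cA$ are globally defined.

\begin{proposition}\label{prop:spectral}
There is a connected Galois \'etale cover $\Sigma^\circ\to Y^\circ$ of a dense Zariski-open $Y^\circ\subset Y$, with group $\Gamma$, and there is a smooth projective equivariant compactification $\Sigma\to\Ybar$ with simple normal crossings boundary $\Delta$, with the following property. There are distinct holomorphic $1$-forms $\lambda_i$ on $\Sigma$, for $i\in I$, with multiplicities $r_i$, such that:
\begin{enumerate}
\item $\Gamma$ permutes the pairs $(\lambda_i,r_i)$, and $\sum r_i=r$, $\sum r_i\lambda_i=0$;
\item $\lambda_i-\lambda_j$ has no zero on $\Sigma^\circ$ for $i\ne j$;
\item near each regular point there is a flat orthogonal basis of $V$ in which, for each $i$, exactly $r_i$ vectors $e$ satisfy $d\log|e|=\Re\lambda_i$.
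\end{enumerate}
\end{proposition}
\begin{proof}
On the regular set, consider the elementary symmetric functions $\sigma_m$ of the forms $2\partial\log|e|$, where $e$ runs over a local orthogonal basis. They are well-defined holomorphic symmetric differentials. They are locally bounded, so they extend to $Y$.

The energy of $u$ is a constant times the integral of $\sum\sqrt{-1}\,\partial\log|e|\wedge\bar\partial\log|e|$ against the $(\dim Y-1)$-st power of the K\"ahler form. It is therefore also finite for a smooth K\"ahler metric on $\Ybar$. So $|\sigma_m|^{2/m}$ is integrable, and $\sigma_m$ is meromorphic along $D$. After passing to a splitting field, shrinking, and resolving, we have all the assertions with $\lambda_i$ meromorphic on $\Sigma$.

It remains to exclude poles. Near a point of $\Ybar$, let $o$ be a point of the building fixed by the local fundamental group, and put $\delta=d(u,o)$. This function is plurisubharmonic on the regular set. It is locally Lipschitz, so it is plurisubharmonic on the part of the neighbourhood lying in $Y$. Its gradient is square-integrable, so it extends subharmonically across $D$ and is locally bounded. Hence the pullback of $\delta^2$ extends plurisubharmonically across $\Delta$. On the regular set, $dd^c\delta^2$ dominates a positive multiple of $\sum\sqrt{-1}\,\lambda_i\wedge\bar\lambda_i$. So the $\lambda_i$ are square-integrable on $\Sigma$, and hence holomorphic.
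\end{proof}

Put $a_i=\Re\lambda_i$, $\lambda_{ij}=\lambda_i-\lambda_j$ and $a_{ij}=a_i-a_j$. If $|I|=1$, then $u$ is constant and $\rho$ is bounded. From now on we assume $|I|\ge2$.

\subsection{Local splittings}
Give $\Sigma^\circ$ the complete metric induced by an invariant hermitian metric on $T_\Sigma(-\log\Delta)$. Norms of forms and vectors refer to this metric unless we say otherwise. Let $b\le1$ be the norm of the canonical section of $\OO(\Delta)$ for an invariant metric.

Logarithmic coordinates give charts of a fixed size around all points of $\Sigma^\circ$. In these charts the metric is uniformly Euclidean, and the forms $\lambda_i$ and $d\log b$ are uniformly bounded along with their derivatives. By the Nullstellensatz, $|\lambda_{ij}|\ge cb^M$ for some $M$. Here and below $c$ denotes a small positive constant.

\begin{definition}
A \emph{splitting} on an open set is a family $P=(P_i)_{i\in I}$ of mutually orthogonal flat idempotents of $\cA$, of ranks $r_i$. It is \emph{adapted} if $V=\bigoplus P_iV$ is orthogonal for every norm $|\cdot|_y$, and $d\log|v|=a_i$ for every nonzero flat $v\in P_iV$.
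\end{definition}

If $P$ is adapted, then $|X|=\max|P_iXP_j|$ for $X\in\cA$. Moreover $d\log|X|=a_{ij}$ for nonzero flat $X\in P_i\cA P_j$. If $|v-1|_y<1$, then $vPv^{-1}$ is again adapted near $y$.

\begin{lemma}\label{lem:local}
Let $s=\epsilon_0b^{3M}$ with $\epsilon_0>0$ small enough. There is an open cover of $Y^\circ$ by sets carrying adapted splittings, such that any two of them, $P$ and $P'$, satisfy $P'=vPv^{-1}$ on the overlap with $|v-1|<e^{-s}$.
\end{lemma}
\begin{proof}
We first construct an adapted splitting on the ball of radius $cb(y)^{2M}$ about $y$. In a chart at $y$, choose a unit vector on which all the $a_{ij}$ have absolute value at least $cb^M$. Order $I$ so that the values of the $a_i$ on this vector decrease. Call a piecewise linear path \emph{steep} if the $a_i$ are strictly ordered in this way on its tangent vectors.

There are regular points $p,q$ at distance about $cb^M$ on either side of $y$ such that every regular point of the ball lies on a steep path from $p$ to $q$. The singular set has codimension $2$, so we may take these paths inside the regular set.

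Put $k_j=\sum_{i\le j}r_i$ and $A_j=\sum_{i\le j}r_ia_i$. Let $x$ be a nonzero flat section of $\bigwedge^{k_j}V$. Along a steep path, $\log|x|$ is locally a maximum of finitely many functions, one for each nonzero coordinate of $x$. The top coordinate has derivative $A_j$ and the others have smaller derivative. So $\log|x|$ grows at rate at most $A_j$, and if it starts at this rate it keeps it. Thus the maximal growth on $\bigwedge^{k_j}V$ from $p$ to $q$ is exactly $\int_p^qA_j$. Likewise every vector of $\bigwedge^{r-k_j}V$ grows at rate at least $-A_j$.

Choose a basis that is orthogonal at both $p$ and $q$, and order it by decreasing growth. Let $V_i$ be spanned by the successive groups of $r_i$ vectors. Then $\det V_{\le j}$ has the maximal growth from $p$ to $q$, and $\det V_{>j}$ has the minimal growth. So their rates are $A_j$ and $-A_j$ at all times, along every steep path. It follows that $V_{\le j}$ and $V_{>j}$ are orthogonal at every point of such a path, and hence so are the $V_i$. For $x\in V_j$, wedging with $\det V_{<j}$ bounds the growth rate of $x$ above by $a_j$, and wedging with $\det V_{>j}$ bounds it below by $a_j$. By continuity the splitting is adapted on the whole ball.

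Now use the concentric balls of half the radius as the cover. If $y$ lies in two of them, both splittings $P,P'$ are adapted on a ball of radius $cb(y)^{2M}$ about $y$. On that ball $X=P'_iP_j$ satisfies $|X|\le1$, and $d\log|X|=a_{ij}$ if $X\ne0$. So $|X|_y\le\exp(-cb(y)^{3M})$ for $i\ne j$. Take $v=\sum_iP'_iP_i$.
\end{proof}

\begin{lemma}\label{lem:periods}
The periods of all the $a_{ij}$ lie in a discrete subgroup of $\R$.
\end{lemma}
\begin{proof}
Transport $P_i\cA P_j$ around a loop in $\Sigma^\circ$, changing splittings by the isometries of Lemma \ref{lem:local}. The result is an $F$-linear automorphism that scales the norm by $\exp\int a_{ij}$. Taking its determinant gives $r_ir_j\int a_{ij}\in\log|F^\times|$.
\end{proof}

\section{Construction of bendings}\label{sec:construction}

We keep the notation of \S\ref{sec:harmonic}. We say that $\lambda$ has \emph{maximal rank} if $|I|=3$ and $\lambda_{12}\wedge\lambda_{23}\neq0$.

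\subsection{Phases}

\begin{lemma}\label{lem:phase}
Let $\zeta\in\mathbb C\setminus\R$ and $\epsilon>0$. There are an integer $N\ge1$ and a smooth $\Gamma$-equivariant map $g=(g_i)\colon\Sigma\to(\R/\Z)^I$ with
$$dg_i=N\bigl(\Re(\zeta\lambda_i)+\eta_i\bigr),$$
such that the following hold.
\begin{enumerate}[(i)]
\item $|\eta_i|\le\epsilon$ and $|\eta_i-\eta_j|\le\epsilon|\lambda_{ij}|$, both for our metric and for a fixed K\"ahler metric on $\Sigma$.
\item The distance $w_{ij}$ from $g_i-g_j$ to $0$ in $\R/\Z$ is at most a constant times $|\lambda_{ij}|$.
\item Every $\Q$-linear relation among the $\lambda_i$ holds among the $dg_i$.
\item If $\lambda$ has maximal rank, each $\eta_i$ is a combination of the $\Re\lambda_j$ and $\Im\lambda_j$ whose coefficients are functions bounded by $\epsilon$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Z_{ij}\subset\Delta$ be the zero locus of $\lambda_{ij}$ as a section of $\Omega^1_\Sigma(\log\Delta)$. The form $\lambda_{ij}$ restricts to zero on the intersection of $Z_{ij}$ with each stratum of $\Delta$. So its local primitives are locally constant on $Z_{ij}$.

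We partition $\Sigma$ into \emph{atoms}. If $\lambda$ is not of maximal rank, the atoms are the points. If it is, there are finitely many irreducible curves on which all the $\lambda_i$ restrict to zero, since they lie in the divisor of $\lambda_{12}\wedge\lambda_{23}$. The atoms are then the connected components of their union, and the remaining points.

Near an atom $A$ there is a primitive $f=(f_i)$ of $(\lambda_i)$ vanishing on $A$. On a small enough neighbourhood, $f_i=f_j$ along $Z_{ij}$. Choose a bump function supported in this neighbourhood and positive on $A$. In the case of maximal rank, $A$ is a compact connected component of $f^{-1}(0)$, so $f$ is proper from a neighbourhood of $A$ to a small ball. We then take the bump function to be a function of $f$ on that neighbourhood.

In this way we obtain a finite $\Gamma$-invariant family of primitives $f^p$ and a partition of unity $\psi_p$. In the case of maximal rank, each $\psi_p$ is locally a smooth function of a primitive of $\lambda$.

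The functions $c^{pq}_i=\Re\zeta(f^p_i-f^q_i)$ are locally constant. They take finitely many values on the intersections of the supports. Let $\phi$ be a $\Q$-linear map from the span of these values to $\Q$ that moves each value very little. On $\{\psi_p>0\}$ put
$$h^p_i=\Re(\zeta f^p_i)+\sum_q\psi_q\cdot\bigl(\phi(c^{pq}_i)-c^{pq}_i\bigr).$$
Then $h^p_i-h^{q}_i=\phi(c^{pq}_i)$. If $N$ is a common denominator of these numbers, the $Nh^p_i$ glue to a map $g_i$ to $\R/\Z$.

Near a point of $Z_{ij}$ we have $c^{pq}_i=c^{pq}_j$ for all the terms that occur. So $h^p_i-h^p_j=\Re\zeta(f^p_i-f^p_j)$ on a neighbourhood of $Z_{ij}$ that does not depend on $\phi$. Outside this neighbourhood $|\lambda_{ij}|$ is bounded below. This gives (i) and (iv) for $\phi$ close enough to the identity. Property (iii) follows from the linearity of $\phi$.

For (ii), let $f$ be a holomorphic function vanishing at the origin of a chart on $\Sigma$ with coordinates $x_l$. Along any arc $x(t)$ through the origin,
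$$t\,\frac{df}{dt}=\sum_l\frac{t\dot x_l}{x_l}\cdot x_l\,\partial_lf,$$
where we omit the coordinates that vanish on the arc. By the valuative criterion for integral closure, $|f|$ is at most a constant times $\max_l|x_l\partial_lf|$ near the origin. Apply this to $f^p_i-f^p_j$ at the points of $Z_{ij}$, and use compactness.
\end{proof}

Fix $g$ as in the lemma, with $\epsilon$ small in terms of $\zeta$. Then $a_{ij}$ and $d(g_i-g_j)$ are uniformly independent on $\Sigma^\circ$. In particular the \emph{walls} $\{w_{ij}=0\}$, for $i\neq j$, are smooth real hypersurfaces in $\Sigma^\circ$.

\subsection{Gluing the splittings}
Adapted splittings do not glue globally. The next theorem says that they can be glued if we allow $P_i$ and $P_j$ to jump across the wall $\{w_{ij}=0\}$.

\begin{theorem}\label{thm:gluing}
There are idempotents $P_\theta(y)\in\cA_y$, for $y\in Y^\circ$ and $\theta\in\R/\Z$, such that:
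\begin{enumerate}
\item for each $y$ there is a splitting $Q$, adapted near $y$, with $P_\theta(y)=\sum_{g_i(y)=\theta}Q_i$ for all $\theta$;
\item for each arc $J\subset\R/\Z$, the sum $P_J=\sum_{\theta\in J}P_\theta$ is a flat section of $\cA$ on the open set where no $g_i$ is an endpoint of $J$.
\end{enumerate}
\end{theorem}

Here the indices $i$ are defined locally on $Y^\circ$, by choosing a lift to $\Sigma^\circ$.

\begin{proof}
\emph{Step 1: weights.} For $i\ne j$, let $\xi_{ij}$ be the shortest vector field with
$$a_{ij}(\xi_{ij})=1,\qquad \xi_{ij}(g_i-g_j)=0.$$
Then $|\xi_{ij}|\cdot|\lambda_{ij}|$ is bounded. For $0<\kappa\le1$ and $k\ge0$ put
$$m^k_{ij}=s+\kappa\log(1+ks)\,w_{ij},$$
where $w_{ii}=0$. Since $\xi_{ij}$ preserves $w_{ij}$, we have $|\xi_{ij}(m^k_{ij})|\le(s+\kappa w_{ij})\,|\xi_{ij}(\log s)|$. Now $d\log s$ is bounded, and $s/\epsilon_0$ and $w_{ij}$ are bounded by multiples of $|\lambda_{ij}|$. So we can choose $\epsilon_0$ and $\kappa$ so small that, for all $k$,
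\begin{equation}\label{eq:slope}
|\xi_{ij}(s)|\le\tfrac18,\qquad|\xi_{ij}(m^k_{ij})|\le\tfrac12 .
\end{equation}
By the triangle inequality for $w$, we also have, for all $i,l,j$,
\begin{equation}\label{eq:subadd}
m^k_{il}+m^k_{lj}\ge m^k_{ij}+s,\qquad m^k_{ij}\le m^{k+1}_{ij}\le m^k_{ij}+s .
\end{equation}

\emph{Step 2: approximate splittings.} For a splitting $P$ adapted near $y$, put
$$\fn_k(P)=\{X\in\cA_y:\ |P_iXP_j|_y<e^{-m^k_{ij}(y)}\text{ for all }i,j\}.$$
By \eqref{eq:subadd} we have $\fn_k\cdot\fn_k\subset\fn_{k+1}\subset\fn_k$. So $1+\fn_k$ is a group, $1+\fn_{k+1}$ is a normal subgroup, and the quotient is the abelian group $\fn_k/\fn_{k+1}$.

Say that $P'\sim_kP$ if $P'=vPv^{-1}$ with $v\in1+\fn_k(P)$. In that case $\fn_k(P')=\fn_k(P)$ and $\fn_{k+1}(P')=\fn_{k+1}(P)$. So $\sim_k$ is an equivalence relation, and it is an open condition on $y$. Let $\cD_k$ be the sheaf on $Y^\circ$ of adapted splittings modulo $\sim_k$. Lemma \ref{lem:local} gives a global section of $\cD_0$.

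Suppose we are given a global section of $\cD_k$, represented locally by splittings $P$. The stabilizer of $P$ in $1+\fn_k$ is block diagonal, so it lies in $1+\fn_{k+1}$. Hence the local lifts of our section to $\cD_{k+1}$ form a torsor under the sheaf
$$\fn_k/\fn_{k+1}=\bigoplus_{i\ne j}\cF_{ij},\qquad
\cF_{ij}=\frac{\{X\in P_i\cA P_j:\ |X|<e^{-m^k_{ij}}\}}{\{X\in P_i\cA P_j:\ |X|<e^{-m^{k+1}_{ij}}\}}.$$
Conjugation by $1+\fn_k$ is trivial on $\fn_k/\fn_{k+1}$. So neither this decomposition nor the norm of a nonzero element of $\cF_{ij}$ depends on the choice of $P$. The $\cF_{ij}$ define a sheaf $\cF$ on the finite covering space $Y'\to Y^\circ$ of ordered pairs $i\ne j$. To lift our section, it suffices to show that $H^1(Y',\cF)=0$.

\emph{Step 3: vanishing.} The $\xi_{ij}$ define a vector field on $Y'$. By \eqref{eq:slope} and completeness, its trajectory from $y$ exists up to time $T=4s(y)$, and $s\le2s(y)$ along it.

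For a nonzero flat $X\in P_i\cA P_j$, both $\log|X|+m^k_{ij}$ and $\log|X|+m^{k+1}_{ij}$ increase along the trajectory, at rate at least $\frac12$. It follows that a germ of $\cF$ at any time extends uniquely to all earlier times. The same is then true for any $\cF$-torsor, so $H^1([0,T],\cF)=0$.

We claim that every section of $\cF$ over $[0,T]$ vanishes at time $0$. Otherwise it vanishes nowhere, by uniqueness. Its value of $\log|X|+m^{k+1}_{ij}$ is at least $0$ at time $0$, and so at least $T/2$ at time $T$. But at time $T$ this value is less than $m^{k+1}_{ij}-m^k_{ij}\le2s(y)=T/2$. This proves the claim.

Let $\Phi\colon Y'\times[0,1]\to Y'$ send $(y,\tau)$ to the point at time $4\tau s(y)$ on the trajectory from $y$. Let $\mathrm{pr}$ be the projection to $Y'$. By proper base change, $R^1\mathrm{pr}_*\Phi^*\cF=0$, and restriction to $\tau=0$ is the zero map $\mathrm{pr}_*\Phi^*\cF\to\cF$. The identity of $H^1(Y',\cF)$ therefore factors as
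$$H^1(Y',\cF)\to H^1(Y'\times[0,1],\Phi^*\cF)=H^1(Y',\mathrm{pr}_*\Phi^*\cF)\xrightarrow{\ 0\ }H^1(Y',\cF).$$
So $H^1(Y',\cF)=0$.

\emph{Step 4: the limit.} We now have compatible global sections of all the $\cD_k$. Choose representatives $P^k$ at $y$. For a subset $I'\subset I$, the sums $\sum_{i\in I'}P^l_i$ for $l\ge k$ differ from one another by at most
\begin{equation}\label{eq:error}
\max_{i\in I',\,j\notin I'}e^{-m^k_{ij}(y)}.
\end{equation}
This tends to $0$ if $g_i(y)\ne g_j(y)$ for all $i\in I'$ and $j\notin I'$. So we may define $P_\theta(y)=\lim_k\sum_{g_i(y)=\theta}P^k_i$. These are orthogonal idempotents, at distance less than $1$ from the corresponding sums of the $P^0_i$. They are therefore conjugate to those sums by some $v$ with $|v-1|<1$. This gives (1).

On the open set in (2), the bound \eqref{eq:error} tends to $0$ locally uniformly, and each $P^k$ represents the section of $\cD_k$ on a neighbourhood of $y$. So in a local trivialization $P_J$ is a continuous map to the totally disconnected space $M_r(F)$. It is therefore locally constant.
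\end{proof}

Choose distinct points $\theta_0,\dots,\theta_r\in[0,1)$. Let $U_p\subset Y^\circ$ be the set where no $g_i$ equals $\theta_p$. On $U_p$, let $g^p_i\in(\theta_p,\theta_p+1)$ be the lift of $g_i$. With $Q$ as in the theorem, put
$$E_{pq}=\sum_i(g^q_i-g^p_i)\,Q_i .$$
Up to sign, this is $P_J$ for the arc $J$ between $\theta_p$ and $\theta_q$, so it is flat. Condition (a) of Definition \ref{def:bending} is clear. Condition (b) holds because $g$ is continuous on the compact space $\Sigma$, and at each point of $\Sigma$ it avoids some $\theta_p$. We call $E$ the \emph{bending along $g$}.

\subsection{Points over $\Zbar$}

\begin{proposition}\label{prop:Zbar}
$R(\Zbar)$ is Zariski-dense in $R$.
\end{proposition}
\begin{proof}
Rumely's theorem \cite{Rum,MB} states that an irreducible separated $\OO_K$-scheme of finite type has a $\Zbar$-point if it surjects onto $\operatorname{Spec}\OO_K$ and has geometrically irreducible generic fibre. Let $\mathscr R$ be the closure of $R$ in the representation scheme over $\OO_K$. Removing the closure of a proper closed subset of $R$ does not remove any component of a fibre of $\mathscr R$. So it suffices to show that $\mathscr R$ has nonempty fibre over each prime $\mathfrak p$.

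Let $\mathfrak p$ lie over $\ell$, and normalize $|\ell|=e^{-1}$. If the fibre is empty, then $\ell h=1$ on $R$ for some polynomial $h$ in the coordinates with $\mathfrak p$-integral coefficients. To rule this out, we find points of $R(\overline{K_{\mathfrak p}})$ whose coordinates have absolute value at most $e^{O(\epsilon)}$, for arbitrarily small $\epsilon$.

Embed $K(R)$ in a finite extension $F$ of $K_{\mathfrak p}$. If $\rho$ is bounded there is nothing to prove. Otherwise take $\zeta=-1+\epsilon\sqrt{-1}$, and choose $g$ with $|\eta_i|\le\epsilon$. Bend along $g$, and specialize $z$ to an element of $\overline F$ with $|z|=e^{-1/N}$. On $U_p$ define new norms by
$$|v|'_y=\max_i\,|z|^{-g^p_i(y)}\,|Q_iv|_y .$$
They depend only on the $P_\theta(y)$. They are continuous in $y$ by Theorem \ref{thm:gluing}, and they are compatible with the regluing by $z^{E_{pq}}$.

Off the walls the $Q_i$ are flat, and $d\log|v|'$ on $Q_iV$ is
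$$a_i+N^{-1}dg_i=-\epsilon\,\Im\lambda_i+\eta_i=O(\epsilon).$$
Represent the generators of $\pi_1(Y)$ by loops transverse to the walls, of length bounded independently of $\epsilon$. Their images under $\rho_z$ distort the norm at the base point by at most $e^{O(\epsilon)}$. Over $\overline F$ this norm has an orthogonal basis whose norms are within a factor $e^\epsilon$ of $1$. In this basis $\rho_z$ is a point of the required kind.
\end{proof}

\subsection{Abelian bendings}

\begin{proposition}\label{prop:dichotomy}
Fix a $\Qbar$-embedding $\Omega\subset\bigcup_mk((t^{1/m}))$ for which $\rho$ is unbounded. Then one of the following holds.
\begin{enumerate}
\item Some abelian bending has a Hamiltonian $H$ with $|H|\ne1$.
\item We have $r=3$, and there are a dense Zariski-open $Y'\subset Y$ and a morphism $f\colon Y'\to Z$ to a smooth affine curve, which is a topological fibre bundle with connected fibres, such that $\rho|_{Y'}$ factors through $\pi_1(Z)$.
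\end{enumerate}
\end{proposition}
\begin{proof}
The representation $\rho$ is defined over some $F=k((t^{1/m}))$, and $|I|\ge2$. Say that $\lambda$ is \emph{real} if the $\lambda_i$ are real multiples of a single form. This always holds when $|I|=2$.

\emph{Case 1: $\lambda$ is neither real nor of maximal rank.} Then $r=3$, and $h=\lambda_{23}/\lambda_{12}$ is a rational function that is not a real constant. We may assume $\dim Y=2$, as otherwise (2) is trivial. If $h$ is nonconstant, then $dh\wedge\lambda_{12}=0$, since the forms are closed. If $h$ is constant, the periods of $\lambda_{12}$ lie in a lattice by Lemma \ref{lem:periods}, so $\lambda_{12}$ is pulled back from an elliptic curve.

Either way, the common kernel of the $\lambda_i$ is a $\Gamma$-invariant foliation with a rational first integral. It descends to $Y$. After Stein factorization and shrinking, it is given by a bundle $f\colon Y'\to Z$ as in (2).

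The norm is constant along the fibres of $f$. So the fundamental group of a fibre maps to a bounded normal subgroup of the image of $\rho$. This subgroup is trivial or Zariski-dense. If it were dense, its $\OO_F$-span in $\End(\mathfrak{sl}_3)$ would be a lattice, by Burnside's theorem. The image of $\rho$ normalizes this lattice and would be bounded. So the subgroup is trivial, and (2) holds.

\emph{Case 2: $\lambda$ is real or of maximal rank.} Choose a general test curve $S$. Then choose $g$ with $\zeta=\sqrt{-1}$ and $\epsilon$ small. We show that the bending $E$ along $g$ satisfies (1).

Let $O$ be a connected component of the open subset of $\Sigma$ where the $g_i$ are pairwise distinct. We claim that no $a_{ij}$ with $i\ne j$ is exact on $O$. Choose a smooth function $\chi\ge0$ of the differences $g_i-g_j$ that vanishes where some difference is near $0$, and is not identically zero on $O$. Then $\chi|_O$ has compact support.

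Suppose $\lambda$ is real. By Lemma \ref{lem:periods} the $\lambda_i$ are rational multiples of one form. By Lemma \ref{lem:phase}(iii), so are the $dg_i$. Hence $\chi\,d(g_i-g_j)$ is closed. Let $\Theta$ be the K\"ahler form on $\Sigma$. By Lemma \ref{lem:phase}(i), the form
$$a_{ij}\wedge\chi\,d(g_i-g_j)\wedge\Theta^{\dim Y-1}$$
has constant sign and is not identically zero on $O$. By Stokes' theorem $a_{ij}$ is not exact.

Suppose $\lambda$ has maximal rank. Then $\chi\,d(g_1-g_2)\wedge d(g_2-g_3)$ is closed. By Lemma \ref{lem:phase}(iv), its product with $a_{12}\wedge a_{23}$ is
$$\chi N^2\,(1+O(\epsilon))\;\Re\lambda_{12}\wedge\Re\lambda_{23}\wedge\Im\lambda_{12}\wedge\Im\lambda_{23}.$$
This again has constant sign and is not identically zero on $O$. Each $a_{ij}$ divides $a_{12}\wedge a_{23}$, so the claim follows in the same way.

The set $O^\circ=O\cap\Sigma^\circ$ is connected, and no $a_{ij}$ is exact on it, since loops in $O$ can be moved off $\Delta$. On $O^\circ$ the idempotents $Q_i=P_{g_i}$ form an adapted splitting. A nonzero flat section $X$ of $Q_i\cA Q_j$ on $O^\circ$ would give a primitive $\log|X|$ of $a_{ij}$. So there is none for $i\ne j$.

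Thus the $Q_i$ are \emph{central} idempotents in the algebra of flat sections of $\cA$ on $O^\circ$. This algebra is defined over $K(R)$. Hence the $Q_i$ are defined over $\Omega$, and their Galois conjugates are again central idempotents, so they all commute. The walls are nowhere dense and the $E_{pq}$ are flat. It follows that $E$ is an abelian bending over $\Omega$.

It remains to compute $|H|$. By Lemma \ref{lem:ham} we may use bases compatible with the splittings of Theorem \ref{thm:gluing}(1). Along an edge $e$, let $m_i=g^q_i-g^p_i$ be the eigenvalue of $E_e=E_{pq}$ on $Q_iV$. The determinant of the $m$-eigenspace has logarithmic growth rate $\sum_{m_i=m}r_ia_i$. The norms of the basis vectors cancel at each vertex, so
$$\log|H|=\sum_e\int_e\sum_ir_i\,(g^q_i-g^p_i)\,a_i=\pm\int_{S^\circ}\sum_ir_i\,a_i\wedge dg_i .$$
The second equality is Stokes' theorem on each face, applied on the preimage of the curve in $\Sigma$, where the forms are smooth. The last integral equals
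$$-N\Bigl(\int_{S^\circ}\sum_ir_i\,\Re\lambda_i\wedge\Im\lambda_i+O(\epsilon)\Bigr).$$
For $S$ general, the $\lambda_i$ do not all vanish on $S$, so the integral in parentheses is positive. Hence $|H|\ne1$ for $\epsilon$ small.
\end{proof}

\begin{remark}\label{rem:rank4}
For $r=4$, the $\lambda_i$ on a surface can have complex rank two at a general point while the $a_i$ have real rank three. The fibres of $g$ are then circles, and the argument for centrality in Case 2 fails. We do not know how to stay within one number field in that situation.
\end{remark}

\section{Potential density for curves}\label{sec:curves}

In this section $Y$ is a curve and $r=3$. We need boundary conditions somewhat more general than Steinberg fibres, to allow for multiple fibres in \S\ref{ss:proof}.

\begin{proposition}\label{prop:curves}
Suppose that each $\cC_i$ is a Steinberg fibre or a semisimple conjugacy class. Then $R(\OO_L)$ is dense in $R$ for some number field $L$.
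\end{proposition}

\subsection{Coverings by cells}
We work over $\Qbar$. A \emph{cell} is a variety $\Gm^a\times\mathbb A^b$. A constructible set is \emph{covered} if it is a finite union of images of morphisms from cells. A morphism from a cell to a torus is given by monomials, so its fibres are finite unions of cells. Hence the fibres of a morphism from a covered set to a torus are covered.

Let $B=TU\subset\SL_3$ be the upper triangular subgroup, and write $\dot w$ for a representative of a Weyl group element $w$.

\begin{lemma}[cf.\ \cite{Deo}]\label{lem:deodhar}
For any $w_0,\dots,w_k$ and $w$, the set of $(p_1,\dots,p_k)\in U^k$ with $\dot w_0p_1\dot w_1\cdots p_k\dot w_k\in BwB$ is covered.
\end{lemma}
\begin{proof}
A morphism from a cell to $Bw'B$ can be written as $b\dot w'u$, with $b\in B$ and $u\in U$ regular functions. Replacing $p_k$ by $up_k$, we reduce by induction to $k=1$.

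Take a reduced word $w_1=s_1\cdots s_l$. There are coordinates on $U$ in which $p_1\dot w_1B=x_1(z_1)\dot s_1\cdots x_l(z_l)\dot s_lB$, where $x_j$ is the root subgroup of $s_j$. Choose the $z_j$ in turn. If the product so far is $b\dot w'u$, then $b\dot w'u\,x_j(z_j)\dot s_j$ lies in one fixed double coset for all $z_j$, except possibly for one value that is a regular function of $u$. So at each step $z_j$ ranges over a copy of $\mathbb A^1$, of $\Gm$, or of a point.
\end{proof}

Let $X$ be an $\SL_3$-variety and $\mu\colon X\to\SL_3$ a morphism that is equivariant for conjugation. Call $(X,\mu)$ \emph{good} if $\mu^{-1}(BwB)$ is covered for every $w$. A \emph{reflection} is a matrix $\alpha(1+v\otimes\ell)$ with $\alpha$ a scalar and $\ell(v)\ne0,-1$.

\begin{lemma}\label{lem:good}
The following are good: a Steinberg fibre of $\SL_3$; a conjugacy class of reflections; $\SL_3^2$ with the commutator map; and the product of two good pairs, with the product map.
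\end{lemma}
\begin{proof}
Every element of the Steinberg fibre of $t\in T$ is $B$-conjugate to some $\dot w_1tp\dot w_1^{-1}$ with $p\in U$, so Lemma \ref{lem:deodhar} applies. A class of reflections is the variety of non-incident pairs of a line and a plane. It has finitely many $B$-orbits, and each is an image of the cell $B$.

For the commutator, write $x=u_1n_1u_2$ and $y=u_3n_2u_4$, with $u_i\in U$ and $n_i\in T\dot w_i$. Then
$$[x,y]=u_1\cdot n_1(u_2u_3)\,n_2\,(u_4u_2^{-1})\,n_1^{-1}(u_1^{-1}u_4^{-1})\,n_2^{-1}\cdot u_3^{-1}.$$
The three bracketed terms and $u_3$ are coordinates on $U^4$. Move the torus factors to the left and apply Lemma \ref{lem:deodhar}.

Finally let $(X,\mu)$ and $(X',\mu')$ be good. Conjugation by regular $U$-valued functions shows that $\mu^{-1}(B\dot w_1)$ and $\mu'^{-1}(\dot w_2B)$ are covered. Every point of $X\times X'$ is $U$-conjugate to some $(x,p\cdot x')$, with $x$ and $x'$ in such sets and $p\in U$. Its image lies in $BwB$ exactly when $\dot w_1p\dot w_2$ does. Apply Lemma \ref{lem:deodhar} once more.
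\end{proof}

\subsection{Short words}
We recall a known fact about matrices; the argument is that of \cite{Ufn}.

\begin{lemma}\label{lem:words}
The ring of conjugation invariants of tuples of $3\times3$ matrices over $\Qbar$ is integral over the subring generated by the coefficients of the characteristic polynomials of the words of length at most $3$.
\end{lemma}
\begin{proof}
By Hilbert's null cone criterion, it suffices to show that if all such words are nilpotent, then all long words vanish. Suppose not. Let $w$ be the lexicographically least infinite word with no vanishing prefix. Choose a row vector $x$ killed by no prefix of $w$. For $0\le j\le3$ write $w=p_jw_j$ with $p_j$ of length $j$.

No prefix of $w_j$ kills $xp_j$. If $w_l<w_j$, then $p_jw_l<w$, so the long prefixes of $w_l$ do kill $xp_j$. If the $w_j$ were distinct, the four vectors $xp_j$ would therefore be independent. So two of the $w_j$ agree. Then $w$ is eventually periodic, and its period is a non-nilpotent word of length at most $3$. This is a contradiction.
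\end{proof}

\subsection{Proof of Proposition \ref{prop:curves}}
Fill in the punctures where $\cC_i=\{1\}$. Each remaining $\cC_i$ is a Steinberg fibre or a class of reflections. If a puncture remains, we can lift the $\cC_i$ to $\SL_3$ so that the generic point $\rho$ lifts to a solution of
\begin{equation}\label{eq:relation}
[A_1,B_1]\cdots[A_h,B_h]\,M_1\cdots M_n=1,\qquad M_i\in\cC_i .
\end{equation}

Suppose this solution lies in a covered set of solutions. Then some cell maps dominantly to $R$, because $R$ is a component. Its image contains a point of $R(\Zbar)$ by Proposition \ref{prop:Zbar}, and Lemma \ref{lem:units} finishes the proof. This applies in the first two of the following three cases.

\emph{Case 1: some $\cC_i$ is a Steinberg fibre.} Say $\cC_n$ is the fibre of $t\in T$. The other factors of \eqref{eq:relation} form a good pair $(X,\mu)$. Up to conjugation, the solutions are the points of $\mu^{-1}(t^{-1}U)$. This is a fibre of $\mu^{-1}(B)\to T$, so it is covered. Since $\SL_3$ is covered, so is the set of all solutions.

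\emph{Case 2: all the $\cC_i$ are classes of reflections, and $n\ge2$.} Write $M_{n-1}=\alpha(1+v\otimes\ell)$ and $M_n=\alpha'(1+v'\otimes\ell')$. The numbers $\alpha$, $\alpha'$ and $c'=\ell'(v')$ are fixed by the classes.

We may choose the presentation so that $v$ and $v'$ are independent for $\rho$. Indeed, every simple arc between these two punctures makes them adjacent in some standard presentation. The complement of a neighbourhood of one such arc has a fundamental group generated by simple loops $x$ based on its boundary. Rerouting the arc along $x$ replaces $v'$ by $\rho(x)^{\pm1}v'$. If $v$ and $v'$ were parallel for all arcs, their line would be invariant under $\rho$, contradicting Zariski density.

Consider the solutions with $v,v'$ independent. After conjugation and scaling, $v'=e_1$ and $v=xe_1+e_2$ for a scalar $x$. Let $(X,\mu)$ be the good pair formed by the other factors, and put $W=(\alpha\alpha'\mu)^{-1}$. Then
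$$W=1+e_1\otimes\ell'+v\otimes\ell''$$
for some covector $\ell''$. So $W$ has third row $(0,0,1)$, and
\begin{equation}\label{eq:reflection}
W_{11}-xW_{21}=1+c'.
\end{equation}
Conversely, such a pair $(W,x)$ determines $\ell''$ and $\ell'$, and hence $M_n$ and $M_{n-1}$, as regular functions. The matrix $M_{n-1}$ lies in the right class because it has determinant $1$.

The condition on the third row says that $W\in B\cup Bs_1B$ and $W_{33}=1$, where $s_1=(1\,2)$. On $Bs_1B$ the function $W_{21}$ is invertible, and \eqref{eq:reflection} determines $x$. On $B$ the scalar $x$ is free, and \eqref{eq:reflection} fixes $W_{11}$. In both cases we get a fibre of a map from a covered set to a torus. So this set of solutions is covered.

\emph{Case 3: $n\le1$.} Adding a puncture with trivial monodromy if necessary, we may assume $n=1$. The genus $h$ is positive, since $\rho$ is Zariski-dense. Lift $\rho$ to $\SL_3$. By Propositions \ref{prop:Zbar} and \ref{prop:criterion}, it suffices to exclude alternative (2) of the latter. So suppose it holds.

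Let $\gamma$ be a simple closed curve, and let $P$ be the projector onto a generalized eigenspace of $\rho(\gamma)$. Cover $Y$ by an annulus around $\gamma$ and the complement of $\gamma$. Put $E=P$ on one component of the overlap and $E=0$ on the other. This bending is abelian, because the conjugates of $P$ are polynomials in $\rho(\gamma)$. Its Hamiltonian is, up to a root of unity, a nonzero power of the eigenvalue. Hence all eigenvalues of all simple closed curves have absolute value $1$.

The surface retracts onto a ribbon graph with one vertex and loops $x_1,\dots,x_{2h}$, any two of which cross once. Two loops span a one-holed torus, in which $x_i$, $x_ix_j^{\pm1}$ and $x_i^2x_j^{\pm1}$ are simple. Three loops $x_i,x_j,x_l$ with $i<j<l$ span a two-holed torus, with boundary curves $x_ix_j^{-1}x_l$ and $x_lx_j^{-1}x_i$. So every word of length at most $3$ in $x_i,x_j^{-1},x_l$ is a power of a simple closed curve. The same holds for words in two of the loops.

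The absolute value is trivial on $\Qbar$. So by Lemma \ref{lem:words}, all invariants of any two or three of the $\rho(x_i)$ have absolute value at most $1$. Applying the lemma again, the same holds for all invariants of $\rho$. This contradicts alternative (2). \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

By the Lefschetz theorem for quasi-projective varieties, a general surface section of $Y$ has the same fundamental group and the same meridians. So we assume $\dim Y\le2$; if $Y$ is a point there is nothing to prove. Say that a Chevalley group has \emph{property $(\mathrm D)$} if the conclusion of Theorem \ref{thm:main} holds for it, for all integral boundary data. This property passes to products. Since there are finitely many components, it may be checked on one geometric component at a time.

\subsection{Central isogenies}\label{ss:isogeny}

\begin{lemma}\label{lem:isogeny}
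Let $G\to G'$ be a central isogeny of Chevalley groups. If $G'$ has property $(\mathrm D)$, then so does $G$.
\end{lemma}
\begin{proof}
Let $A$ be the kernel. Over $\Qbar$, the map of representation varieties is a torsor under the finite group $\Hom(\pi_1(Y),A)$ over a union of connected components. So the quotient of $X_G(Y)$ by this group is a union of connected components of $X_{G'}(Y)$. Hence each component $W$ of $X_{G,\underline C}(Y)$ maps finitely onto a component $W'$ of $X_{G',\underline C'}(Y)$, where $\underline C'$ is the image of $\underline C$. Moreover, every representation with class in $W'$ has a lift with class in $W$.

The map $G\to G'$ is finite flat of degree $|A|$, and \'etale over $\Z[1/|A|]$. So a lift of an element of $G'(\OO_L)$ is integral over an extension of $L$ of degree at most $|A|$, unramified outside $|A|$. By Hermite's theorem these extensions have a finite compositum $L'$. The lifts of a dense set of $\OO_L$-representations in $W'$ are therefore a dense set of $\OO_{L'}$-representations in $W$.
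\end{proof}

\subsection{Representations that are not Zariski-dense}\label{ss:nondense}

\begin{lemma}\label{lem:nondense}
Split tori have property $(\mathrm D)$. Now let $W$ be a component of $X_{\PGL_r,\underline C}(Y)$ whose generic point is represented by a semisimple $\rho$ that is not Zariski-dense. If $r=3$, assume that $\PGL_2$ has property $(\mathrm D)$. Then the classes of $\OO_L$-representations are dense in $W$ for some $L$.
\end{lemma}
\begin{proof}
Consider a nonempty fibre, over a $\Zbar$-point, of a homomorphism from a diagonalizable group to a split torus. Its components are cosets of a subtorus. Each component has a $\Zbar$-point: the group $\Zbar^\times$ is divisible, so it is a retract of $\Qbar^\times$, and torsion points meet every component of the kernel. Translating by units shows that integral points are potentially dense in the fibre. This proves the first assertion.

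The Zariski closure of the image of $\rho$ is a proper reductive subgroup. Up to conjugacy it is finite, or lies in the normalizer $T\rtimes S_r$ of the diagonal torus, or $r=3$ and it lies in the Levi subgroup $\GL_2$ or in the image of the adjoint representation of $\PGL_2$. In the finite case $W$ is a point, represented over $\Zbar$.

In the second case, the representations into $T\rtimes S_r$ with the same projection to $S_r$ as $\rho$ form the diagonalizable group $Z^1(\pi_1(Y),T)$. The values on the elements $\gamma_i^{r!}$ give a homomorphism from this group to $T^n$, and $\rho$ maps to a $\Zbar$-point. The boundary data are constant on the component of the fibre through $\rho$. So this component dominates $W$, and the first paragraph applies.

In the last two cases, $\rho$ has integral boundary data as a representation into $\GL_2$ or $\PGL_2$. The component of the corresponding relative character variety through $\rho$ dominates $W$. Both groups have property $(\mathrm D)$, the first by Lemma \ref{lem:isogeny} applied to $\GL_2\to\PGL_2\times\Gm$. Both map to $\PGL_3$ over $\Z$.
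\end{proof}

\subsection{The proof}\label{ss:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
There is a central isogeny from $G$ to a product of a split torus and copies of $\PGL_2$ and $\PGL_3$. By Lemmas \ref{lem:isogeny} and \ref{lem:nondense}, it suffices to prove the following, first for $r=2$ and then for $r=3$: if $\cC$ consists of Steinberg fibres and $R$ is a dense component of $\Hom_\cC(Y)$, then $R(\OO_L)$ is dense in $R$ for some $L$.

By Proposition \ref{prop:Zbar}, $R(\Zbar)$ is dense, so Proposition \ref{prop:criterion} applies. We may assume that its second alternative holds. For the embedding it provides, $\rho$ is unbounded, because a bounded representation is conjugate to an integral one over a finite extension and so has integral invariants. Moreover all Hamiltonians of abelian bendings have absolute value $1$. By Proposition \ref{prop:dichotomy} we conclude that $r=3$ and $\rho|_{Y'}=f^*\rho'$, for a bundle $f\colon Y'\to Z$ with connected fibres over a curve.

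Let $\delta_j$ be the loops around the punctures of $Z$. The meridian of a divisor in $\Ybar\setminus Y'$ maps to $1$ or to a conjugate of a positive power of some $\delta_j$, and every $\delta_j$ occurs. So the eigenvalue ratios of $\rho'(\delta_j)$ are algebraic units. Let $\cC'_j$ be the conjugacy class of $\rho'(\delta_j)$ if this element is semisimple, and the Steinberg fibre containing it otherwise.

In the latter case $\rho'(\delta_j)$ has infinite order. So the only divisors over that puncture are components of $D$, and there $\cC$ constrains only the semisimple part. It follows that pullback by $f$ defines a morphism $\Hom_{\cC'}(Z)\to\Hom_\cC(Y)$.

Let $R'$ be a component of $\Hom_{\cC'}(Z)$ containing $\rho'$. It is a dense component, because $\rho'$ is Zariski-dense. Its image is irreducible and contains the generic point of $R$, so it is dense in $R$. By Proposition \ref{prop:curves}, $R'(\OO_L)$ is dense in $R'$ for some $L$. Pullback preserves integrality, so $R(\OO_L)$ is dense in $R$.
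\end{proof}

\end{document}
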